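\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Op}{\mathrm{Op}_N}

\title[Sobolev norms for critical waves]{Growth of higher Sobolev norms for energy critical wave equations on compact manifolds: Large energy case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of arbitrary energy to the defocusing quintic wave and Klein--Gordon equations on closed three-manifolds. By means of a long-time Strichartz estimate for the nonlinear flow, we show that higher Sobolev norms grow at most polynomially on every flat torus and on every product of a surface with a circle. They grow at most like $e^{C\sqrt{t}}$ in nonpositive curvature, and subexponentially for a generic metric on any closed three-manifold.
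\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed, connected, smooth Riemannian manifold of dimension three, and let $m\geq 0$. We look at real solutions of the energy critical wave equation
\begin{equation}\label{nlw}
(\partial_t^2-\Delta+m)u+u^5=0
\end{equation}
on $\R\times M$. Write $\vec u=(u,\partial_tu)$ and $\HH^s=H^s(M)\times H^{s-1}(M)$. Equation \eqref{nlw} is globally well-posed in $\HH^1$ (see \cite{Gr,SS} for $\R^3$ and \cite{Ka,IM,La} for curved metrics), and it conserves
\[
E[u]=\int_M\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac m2u^2+\frac16u^6\Big)\dd x.
\]
Regularity $\HH^s$ with $s>1$ persists, and iterating the local theory bounds the $\HH^s$ norm by $e^{C|t|}$. Our main result replaces this with a polynomial bound.

\begin{thm}\label{main}
Fix $s>1$ and $E_0>0$. Let $u$ be the solution of \eqref{nlw} given by Proposition \ref{global}, with $E[u]\leq E_0$ and $\vec u(0)\in\HH^s$.
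\begin{enumerate}
\item If $M$ is flat, for instance $M=\R^3/\Gamma$ with any lattice $\Gamma$, then for all $t\in\R$
\[
\|\vec u(t)\|_{\HH^s}\lesssim\|\vec u(0)\|_{\HH^s}+(1+|t|)^{4(s-1)}.
\]
\item If $M$ is the Riemannian product of any closed surface with a circle, the same holds with exponent $7(s-1)$.
\end{enumerate}
The implicit constants depend only on $M$, $m$, $s$ and $E_0$.
\end{thm}

The argument also applies to other metrics. Call $M$ \emph{non-refocusing} if, for all $x,y\in M$ and $t>0$, the set of unit vectors $\xi\in T_yM$ with $\exp_y(t\xi)=x$ has surface measure zero.

\begin{thm}\label{curved}
Let $s$, $E_0$ and $u$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $M$ has nonpositive sectional curvature, then
\[
\|\vec u(t)\|_{\HH^s}\leq Ce^{C\sqrt{|t|}}\big(1+\|\vec u(0)\|_{\HH^s}\big).
\]
\item If $M$ is non-refocusing, then for every $\varepsilon>0$
\[
\|\vec u(t)\|_{\HH^s}\leq C_\varepsilon e^{\varepsilon|t|}\big(1+\|\vec u(0)\|_{\HH^s}\big).
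\]
\end{enumerate}
\end{thm}

\begin{rem}
We are not aware of any earlier bound for \eqref{nlw} on a closed manifold that improves on the exponential one and holds for all time, even at small energy.
\end{rem}

\begin{rem}
The known polynomial bounds for the energy critical Schr\"odinger equation on tori \cite{De,Zh} assume small energy and irrational periods. Theorem \ref{main} needs neither. Part (2) also allows the geodesic flow of the surface to be chaotic.
\end{rem}

\begin{rem}
On any closed three-manifold, the non-refocusing metrics form a residual set. They include the metrics without conjugate points, and all real analytic metrics when $\pi_1(M)$ is infinite. See Proposition \ref{generic}.
\end{rem}

\begin{rem}
We do not claim that the exponents $4$ and $7$ are sharp, and we do not obtain a polynomial bound on hyperbolic manifolds. On the round sphere every wave refocuses periodically, and there we obtain no improvement of the exponential bound.
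\end{rem}

\subsection{Background, and main ideas}
Higher Sobolev norms measure how far the energy has moved toward small scales. Polynomial bounds for them go back to Bourgain \cite{Bo} and Staffilani \cite{St}; see \cite{PTV,DG} for Schr\"odinger equations on manifolds and irrational tori. For wave equations on tori, Feola and Massetti \cite{FM} obtain polynomial bounds for small, very regular data over long finite times.

The classical arguments need the equation to be energy subcritical, so that the nonlinearity at frequency $N$ is smaller than the solution by a power of $N$. For \eqref{nlw} there is no such gain. A wave of frequency $N$ that focuses into a ball of radius $1/N$ evolves by the Euclidean equation for a time about $1/N$. This may multiply the $\HH^s$ norm by a fixed factor, however large $N$ is. The local theory allows one such event in every unit of time.

Our starting point is an idea of Deng \cite{De}, who treated the quintic Schr\"odinger equation on generic irrational tori. In place of a gain on unit intervals, he proved that the high frequency part of the nonlinear solution obeys a scale invariant Strichartz bound on intervals of length $N^\gamma$, as free waves do \cite{DGG}. The $H^s$ norm then grows by a bounded factor on each such interval. This scheme has been carried over to $\mathbb{T}^4$ \cite{Zh} and to waveguides \cite{DDMYY}. In a related direction, Huang and Quinn \cite{HQ} use logarithmically longer Strichartz intervals to improve the exponential bound of \cite{PTV} for the cubic Schr\"odinger equation in nonpositive curvature.

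We follow this scheme. Let $B_j$ be the largest normalized amplitude that the frequencies above $K$ reach during $[j,j+1]$. The high frequency part of the $\HH^s$ norm grows there by a factor at most $1+C(B_j^2+K^{-1})$, so the goal is
\begin{equation}\label{goal}
\sum_{0\leq j<T}B_j^2\lesssim 1.
\end{equation}
For free waves this is Bessel's inequality, because waves that focus at distant times are almost orthogonal. In \cite{De} the passage to the nonlinear flow is a bootstrap, which requires small energy. We use three observations instead.

First, the Duhamel term produced by the distant past may be large in energy, but it is small in amplitude. Second, each unit interval contains a short subinterval on which the nonlinearity is small, and this separates the distant past from the recent past. Third, the recent past enters through a \emph{linear} Gronwall inequality on an interval of length at most two. Together these bound $B_j$ by the amplitude of a single free wave, up to an error $T^{-1/2}$, and \eqref{goal} follows.

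Several tools are borrowed. The control of a critical norm by an amplitude is modelled on the refined Sobolev inequality \cite{GMO} and its use in \cite{BG}. The Bessel argument is the Hal\'asz--Montgomery method \cite{Mo}. Kernel bounds up to logarithmic times go back to B\'erard \cite{Be}. The role of refocusing pairs for \eqref{nlw} was identified by Ibrahim \cite{Ib} and Laurent \cite{La}, and a similar condition on geodesic loops appears in \cite{SZ}.

\subsection{Notations}
Constants, including those implicit in $\lesssim$, may depend on $M,m,s,E_0$, but not on the parameters $T,L,K$ below. We abbreviate $\|\cdot\|_{L^p(M)}$ to $\|\cdot\|_p$. The letters $N,N_i,K,R$ denote numbers in $\{1,2,4,\dots\}$.

Let $\Lambda=\sqrt{1-\Delta}$. Fix a smooth nonincreasing $\varphi$ with $\varphi=1$ on $(-\infty,1]$ and $\varphi=0$ on $[2,\infty)$, and put $\psi(\lambda)=\varphi(\lambda)-\varphi(2\lambda)$. Define
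\[
P_N=\psi(\Lambda/N),\qquad u_N=P_Nu,\qquad P_{\geq K}=\sum_{N\geq K}P_N.
\]
Since $\Lambda\geq1$, we have $P_{\geq1}=1$. Let $\widetilde\psi(\lambda)=\varphi(\lambda/2)-\varphi(4\lambda)$ and $\widetilde P_N=\widetilde\psi(\Lambda/N)$, so that $\widetilde P_NP_N=P_N$.

For $\chi\in C_c^\infty(0,\infty)$, the kernel of $\chi(\Lambda/N)$ is $O(N^3(1+Nd(x,y))^{-A})$ for every $A$, and each derivative costs a factor $N$ (see \cite{BGT}). Hence these operators are uniformly bounded on every $L^p$, and Bernstein's inequalities hold.

If $N_1\geq\dots\geq N_5$ and $1/p=\sum1/p_i\leq1$, then for every $A\geq0$
\begin{equation}\label{product}
\|P_N(u_{N_1}\cdots u_{N_5})\|_p\lesssim_A\min\Big(1,\frac{N_1}{N}\Big)^A\prod_{i=1}^5\|u_{N_i}\|_{p_i},
\end{equation}
and the same holds for $\widetilde P_N$. This follows from $\|P_Nf\|_p\lesssim N^{-2k}\|(1-\Delta)^kf\|_p$, the Leibniz rule and Bernstein's inequality.

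\subsection{Plan of the paper}
Section \ref{prep} contains the norms, the linear and nonlinear estimates, and the global theory in the energy space. The geometry enters only in Section \ref{lin}. In Section \ref{incr} we reduce the growth of the $\HH^s$ norm to \eqref{goal}. In Section \ref{long} we prove \eqref{goal} and deduce both theorems.

\section{Preparations}\label{prep}
For a solution $u$ of \eqref{nlw}, set
\[
z=\Lambda u+i\partial_tu,\qquad F=u^5+(m-1)u.
\]
Then $\|z\|_{H^{s-1}}\sim\|\vec u\|_{\HH^s}$ and $\partial_tz=-i\Lambda z-iF$, that is,
\begin{equation}\label{duhamel}
z(t)=e^{-i(t-t_0)\Lambda}z(t_0)-i\int_{t_0}^te^{-i(t-t')\Lambda}F(t')\dd t'.
\end{equation}
Since $u=\Lambda^{-1}\operatorname{Re}z$, we have $\|u_N\|_p\lesssim N^{-1}\|P_Nz\|_p$ for all $p$.

\subsection{Definition of norms}
\begin{df}
For a function $f$ on $M$, let
\[
\|f\|_{Z_K}=\sup_N\,\min\Big(1,\frac NK\Big)^{2/5}N^{-3/2}\|P_Nf\|_\infty.
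\]
For an integer $T\geq1$, the long-time Strichartz norm of $z$ is
\[
\|z\|_{S_{K,T}}=\Big(\sum_{j=0}^{T-1}\,\sup_{j\leq t\leq j+1}\|z(t)\|_{Z_K}^2\Big)^{1/2}.
\]
\end{df}
Bernstein's inequality and the bound $\min(1,a)\min(1,b)\leq\min(1,ab)$ give
\begin{equation}\label{Zprop}
\|f\|_{Z_K}\lesssim\|f\|_2,\qquad \min\Big(1,\frac RK\Big)^{2/5}\|f\|_{Z_R}\leq\|f\|_{Z_K}.
\end{equation}
We also use two Besov norms of $u$ at a fixed time. For $\sigma\geq0$, put
\begin{gather*}
a_N=N^{5/6}\|u_N\|_{12/5},\qquad c_N=N^{1/12}\|u_N\|_{24},\\
X_\sigma=\Big(\sum_NN^{2\sigma}a_N^2\Big)^{1/2},\qquad Y=\Big(\sum_Nc_N^2\Big)^{1/2}.
\end{gather*}

\subsection{Linear estimates}\label{lin}
The following short-time estimate is classical; see \cite{MSS}.
\begin{prop}[Strichartz estimates]\label{strichartz}
If $|I|\leq2$, $2<p\leq\infty$ and $1/p+1/q=1/2$, then
\[
\|e^{-it\Lambda}P_Nf\|_{L^p(I;L^q)}\lesssim_p N^{2/p}\|P_Nf\|_2.
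\]
\end{prop}

For long times we need only a small gain over the trivial bound on the kernel.
\begin{df}
Let $\omega_N(t)=N^{-3}\|P_Ne^{-it\Lambda}\|_{L^1\to L^\infty}$. A pair $(T,L)$, with $T\geq1$ an integer and $L\geq T^2$, is \emph{dispersive} if
\[
\omega_N(t)\leq T^{-9/4}\qquad\text{whenever }N\geq L\text{ and }T^{-1/2}\leq|t|\leq T.
\]
\end{df}

\begin{prop}[Kernel estimates]\label{kernel}
For every integer $T\geq1$, the pair $(T,L)$ is dispersive in each of the following cases, where $C$ depends only on $M$:
\begin{enumerate}
\item $M$ is a flat torus and $L=CT^{11/4}$;
\item $M$ is the product of a closed surface with a circle and $L=CT^{11/2}$;
\item $M$ has nonpositive curvature and $L=e^{CT}$;
\item $M$ is non-refocusing and $L$ is large enough in terms of $T$.
\end{enumerate}
\end{prop}
\begin{proof}
Throughout, $T^{-1/2}\leq|t|\leq T$ and $N\geq L$.

(1) Let $M=\R^3/\Gamma$. By Poisson summation, the kernel of $P_Ne^{-it\Lambda}$ is $\sum_{\gamma\in\Gamma}k(t,x-y+\gamma)$, where
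\[
k(t,x)=\Big(\frac N{2\pi}\Big)^3\int_{\R^3}e^{iN(x\cdot\eta-t|\eta|)}b(|\eta|)\dd\eta,
\]
\[
b(\rho)=\psi\big(\sqrt{N^{-2}+\rho^2}\big)\,e^{-it(\sqrt{1+N^2\rho^2}-N\rho)}.
\]
As $|t|\leq N$, the amplitude $b$ stays in a bounded subset of $C_c^\infty(1/4,4)$. Integration in polar coordinates gives the usual bound
\[
|k(t,x)|\lesssim N^2|t|^{-1}\big(1+N\big||x|-|t|\big|\big)^{-10}.
\]
For $|t|\leq1$ the sum over $\Gamma$ is therefore $O(N^2/|t|)$.

For $|t|\geq1$ we use the classical lattice point estimate (see \cite{Hl}): a ball of radius $\rho$ contains $c_\Gamma\rho^3+O(1+\rho^{3/2})$ points of $\Gamma$, uniformly in its center. A shell of radius $|t|$ and thickness $2^l/N$ thus contains $O(2^{3l}|t|^{3/2})$ points. Summing over $l\geq0$ bounds the kernel by $O(N^2|t|^{1/2})$.

In both ranges $\omega_N(t)\lesssim T^{1/2}/N$, which proves (1).

(2) Let $e_j$ be an orthonormal basis on the surface with $(1-\Delta)e_j=\nu_j^2e_j$. Up to a constant, the kernel is
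\[
\sum_{\nu_j\leq2N}e_j(x)\overline{e_j(y)}\sum_{n}\psi\Big(\frac{\sqrt{\nu_j^2+n^2}}N\Big)e^{i(n\theta-t\sqrt{\nu_j^2+n^2})},
\]
where $n$ runs over the frequencies of the circle. The inner sum is supported on at most two intervals of length $O(N)$. There the weight has bounded variation, and the second derivative of the phase is comparable in size to $\kappa=|t|\nu_j^2N^{-3}$. By van der Corput's second derivative test \cite{Mo} and partial summation, the inner sum is
\[
\lesssim N\kappa^{1/2}+\kappa^{-1/2}\lesssim N^{1/2}|t|^{1/2}+N^{3/2}|t|^{-1/2}\nu_j^{-1}.
\]
Since $\sum_{\nu_j\leq R}|e_j(x)|^2\lesssim R^2$, we obtain
\[
\omega_N(t)\lesssim N^{-1/2}\big(|t|^{1/2}+|t|^{-1/2}\big)\lesssim(T/N)^{1/2}.
\]
This proves (2).

For the last two cases, let $\mu(r,t)$ be the supremum over $x,y\in M$ of the measure of the set of unit vectors $\xi\in T_yM$ with $d(\exp_y(t\xi),x)\leq2r$. We claim that for $r$ smaller than a constant depending on $M$,
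\begin{equation}\label{egorov}
\omega_N(t)\lesssim\mu(r,t)^{1/2}+N^{-1/2}r^{-C}e^{C|t|}.
\end{equation}
The proof is Egorov's theorem with the time dependence tracked, as in \cite{BR}.

Fix a quantization on $M$. For $q\in C^\infty(T^*M)$ supported in $\{1/8\leq|\xi|\leq8\}$, let $\Op(q)$ be the operator with symbol $q(x,\xi/N)$. Let $H$ be the Hamiltonian field of $|\xi|_g$, and let $\Phi^t$ be its flow, the unit speed geodesic flow. The symbolic calculus \cite{Zw} gives, for some fixed $k$ and every $a\in C^\infty(M)$,
\begin{gather}
\|i[\Lambda,\Op(q)]-\Op(Hq)\|_{L^2\to L^2}\lesssim N^{-1}\|q\|_{C^k},\label{c1}\\
\big\|\big(a-\Op(a\widetilde\psi(|\xi|))\big)P_N\big\|_{L^2\to L^2}\lesssim N^{-1}\|a\|_{C^k},\label{c2}\\
\langle\Op(q)P_N\delta_y,P_N\delta_y\rangle=\Big(\frac N{2\pi}\Big)^3\int_{T_y^*M}q\,\psi(|\xi|)^2\dd\xi+O(N^2\|q\|_{C^k}).\label{c3}
\end{gather}
Differentiate $e^{i\tau\Lambda}\Op(q\circ\Phi^{t-\tau})e^{-i\tau\Lambda}$ in $\tau$. By \eqref{c1} and the bound $\|q\circ\Phi^t\|_{C^k}\lesssim e^{C|t|}\|q\|_{C^k}$, we get
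\[
\|e^{it\Lambda}\Op(q)e^{-it\Lambda}-\Op(q\circ\Phi^t)\|_{L^2\to L^2}\lesssim N^{-1}e^{C|t|}\|q\|_{C^k}.
\]

Now let $0\leq\chi\leq1$ equal $1$ on $B(x,r)$ and vanish outside $B(x,2r)$, with $\|\chi\|_{C^k}\lesssim r^{-k}$. Apply the last bound to $q=\chi^2\widetilde\psi(|\xi|)$. Together with \eqref{c2} and \eqref{c3}, it gives
\[
\|\chi e^{-it\Lambda}P_N\delta_y\|_2^2\lesssim N^3\big(\mu(r,t)+N^{-1}r^{-k}e^{C|t|}\big).
\]
The kernel at $(x,y)$ equals $\langle e^{-it\Lambda}P_N\delta_y,\widetilde P_N\delta_x\rangle$. Both functions in this pairing have $L^2$ norm $O(N^{3/2})$, and $\|(1-\chi)\widetilde P_N\delta_x\|_2\lesssim N^{3/2}(Nr)^{-1}$. Inserting $1=\chi+(1-\chi)$ proves \eqref{egorov}.

(3) On the universal cover, the inverse of the exponential map is $1$-Lipschitz. Hence the directions that arrive within $2r$ of a given lift of $x$ form a set of diameter at most $4r/|t|$. By volume comparison, only $O(e^{C|t|})$ lifts can be reached. Thus $\mu(r,t)\lesssim e^{CT}Tr^2$. In \eqref{egorov}, take $r=e^{-C_1T}$ and then $N\geq e^{C_2T}$, with $C_2\gg C_1\gg1$.

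(4) Suppose $(x_n,y_n,t_n)\to(x,y,t)$ and $r_n\to0$. Identify the unit spheres near $y$ by a local orthonormal frame. Fatou's lemma gives
\begin{equation}\label{usc}
\limsup_n\big|\{\xi:d(\exp_{y_n}(t_n\xi),x_n)\leq2r_n\}\big|\leq\big|\{\xi:\exp_y(t\xi)=x\}\big|.
\end{equation}
By compactness, $\mu(r,t)\to0$ as $r\to0$, uniformly for $T^{-1/2}\leq|t|\leq T$. In \eqref{egorov}, choose first $r$ and then $L$.
\end{proof}

\begin{prop}[A long-time Strichartz estimate]\label{longlin}
Let $(T,L)$ be dispersive and $f\in L^2$. For $0\leq j<T$, put $J_j=[j-1,j+1]\cap[0,T]$ and
\[
\beta_j=\sup_{t\in J_j}\ \sup_{N\geq L}N^{-3/2}\|P_Ne^{-it\Lambda}f\|_\infty.
\]
Then $\sum_{j=0}^{T-1}\beta_j^2\lesssim\|f\|_2^2$.
\end{prop}
\begin{proof}
Choose $N_j\geq L$, $s_j\in J_j$ and $x_j\in M$ so that
\[
\phi_j=N_j^{-3/2}e^{is_j\Lambda}P_{N_j}\delta_{x_j}
\]
satisfies $|\langle f,\phi_j\rangle|\geq\beta_j/2$. We have $\|\phi_j\|_2\lesssim1$, and $\langle\phi_j,\phi_k\rangle=0$ unless $N_j\sim N_k$.

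If $N_j\sim N_k$ and $|j-k|\geq3$, then $1\leq|s_j-s_k|\leq T$. Since $P_{N_j}$ is bounded on $L^\infty$,
\[
|\langle\phi_k,\phi_j\rangle|\lesssim\omega_{N_k}(s_j-s_k)\leq T^{-9/4}.
\]
The Gram matrix of the $\phi_j$ therefore has bounded absolute row sums. By Schur's test, $\sum_j|\langle f,\phi_j\rangle|^2\lesssim\|f\|_2^2$.
\end{proof}

The next statement is not used in the proofs of the theorems. It shows the scope of Theorem \ref{curved}(2).
\begin{prop}\label{generic}
A metric is non-refocusing if it has no conjugate points, or if it is real analytic and $\pi_1(M)$ is infinite. On any closed three-manifold, the non-refocusing metrics form a residual set in the $C^\infty$ topology.
\end{prop}
\begin{proof}
Without conjugate points, $\exp_y^{-1}(x)$ is discrete, and the first claim follows.

Suppose the metric is analytic and $\{\xi:\exp_y(t\xi)=x\}$ has positive measure. Then this set is the whole unit sphere. Since the sphere is connected, all geodesics from a lift of $y$ meet at time $t$ in the universal cover. None of them minimizes beyond time $t$, so the cover is compact and $\pi_1(M)$ is finite. This proves the second claim.

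In the same situation, the map from initial to final directions is a continuous injection between two-spheres, so it is onto. Reversing geodesics, we see that every geodesic from $x$ is at $y$ at time $t$. Hence
\begin{equation}\label{loop}
\exp_y(2t\xi)=y\qquad\text{for every unit vector }\xi\in T_yM.
\end{equation}

Let $U_n$ be the set of metrics with $|\{\xi:\exp_y(t\xi)=x\}|<1/n$ for all $x,y\in M$ and $t\in[1/n,n]$. It is open, because \eqref{usc} also holds along a convergent sequence of metrics.

Let $V_n$ be the set of metrics for which \eqref{loop} fails for all $y\in M$ and $t\in[1/n,n]$. It is open by compactness. It is dense by a theorem of Sogge and Zelditch \cite{SZ}: for a residual set of metrics, the initial directions of geodesic loops at every point have measure zero.

Real analytic metrics are dense, and we have just shown that those in $V_n$ belong to $U_n$. So $U_n$ is dense. Finally, $\bigcap_nU_n$ is the set of non-refocusing metrics.
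\end{proof}

\subsection{Nonlinear estimates}
The next estimate holds at a fixed time. The amplitude must appear to the power two in it, in order to match Proposition \ref{longlin}.
\begin{prop}\label{quintic}
For every $K$ and every $\sigma>0$,
\begin{align}
\|P_K(u^5)\|_2&\lesssim\|z\|_{Z_K}^2X_0Y^2,\label{q1}\\
\|P_{\geq K}(u^5)\|_{H^\sigma}&\lesssim_\sigma\|z\|_{Z_K}^2X_\sigma Y^2.\label{q2}
\end{align}
\end{prop}
\begin{proof}
Expand $u^5$ into products $u_{N_1}\cdots u_{N_5}$ with $R=N_1\geq\dots\geq N_5$. Apply \eqref{product} with
\[
(p_1,\dots,p_5)=(12/5,24,24,\infty,\infty).
\]
For $i=4,5$ we have
\[
\|u_{N_i}\|_\infty\lesssim N_i^{1/2}(R/N_i)^{2/5}\|z\|_{Z_R}=N_i^{1/10}R^{2/5}\|z\|_{Z_R}.
\]
The product of the five norms is therefore at most a constant times
\[
\|z\|_{Z_R}^2\,R^{-1/30}a_R\,(N_2N_3)^{-1/12}c_{N_2}c_{N_3}\,(N_4N_5)^{1/10}.
\]
Bound $c_{N_3}$ by $Y$, and sum over $N_5$, $N_4$, $N_3$ in this order. Each sum is geometric, and $\frac15-\frac16=\frac1{30}$. We get
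\begin{equation}\label{q3}
\|P_N(u^5)\|_2\lesssim_A\sum_R\min\Big(1,\frac RN\Big)^A\|z\|_{Z_R}^2\,r_R,
\end{equation}
where
\[
r_R=Ya_R\sum_{N_2\leq R}\Big(\frac{N_2}R\Big)^{1/30}c_{N_2}.
\]
By the Cauchy--Schwarz and Young inequalities, $\sum_RR^\sigma r_R\lesssim X_\sigma Y^2$ for $\sigma\geq0$. By \eqref{Zprop}, $\min(1,R/K)\|z\|_{Z_R}^2\leq\|z\|_{Z_K}^2$.

Taking $A=1$ and $N=K$ in \eqref{q3} now gives \eqref{q1}. For \eqref{q2}, take $A=\sigma+1$, multiply \eqref{q3} by $N^\sigma$, and sum using
\[
\sum_{N\geq K}N^\sigma\min(1,R/N)^{\sigma+1}\lesssim_\sigma R^\sigma\min(1,R/K).\qedhere
\]
\end{proof}

\subsection{Global well-posedness in $\HH^1$}
The sign of the nonlinearity is used only through the following known result.
\begin{prop}\label{global}
For all data in $\HH^1$, equation \eqref{nlw} has a unique solution with $\vec u\in C(\R;\HH^1)$ and $u\in L^5_{\mathrm{loc}}(\R;L^{10})$. It conserves the energy, depends continuously on the data, and is smooth if the data are smooth. If $E[u]\leq E_0$, then for every interval $I$ with $|I|\leq2$,
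\begin{equation}\label{apriori}
\sup_{t\in\R}\|z(t)\|_2+\|u\|_{L^5(I;L^{10})}\lesssim1.
\end{equation}
\end{prop}
\begin{proof}
For well-posedness and regularity see \cite{SS,Ka,IM,La}. The energy controls $\|z\|_2$ even when $m=0$, since $L^6(M)\subset L^2(M)$.

The bound on the $L^5L^{10}$ norm in terms of the energy alone is due to Bahouri and G\'erard \cite{BG} on $\R^3$ with $m=0$. It transfers to flat tori by finite speed of propagation. On an arbitrary closed three-manifold it is proved by Laurent \cite{La} for $m=1$.

Changing $m$ adds a forcing term of norm $O(|I|)$ in $L^1(I;L^2)$. By the usual stability argument, the bound for one value of $m$ gives it for any other on intervals of length $c(E_0)>0$. Finitely many such intervals cover $I$.
\end{proof}

By continuous dependence and weak lower semicontinuity of the $\HH^s$ norm, it suffices to prove the theorems for smooth solutions. From now on $u$ is smooth, $E[u]\leq E_0$, and $\sigma=s-1$.

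\begin{lem}\label{local}
Let $|I|\leq2$ and $t_0\in I$. Then
\begin{gather}
\|F\|_{L^1(I;L^2)}+\|X_0\|_{L^{12}(I)}+\|Y\|_{L^{24/11}(I)}\lesssim1,\label{l1}\\
\|u_N\|_{L^4(I;L^\infty)}\lesssim N^{1/4},\qquad\|u_N\|_{L^3(I;L^\infty)}\lesssim N^{1/6},\label{l2}\\
\sup_{t\in I}\|z(t)\|_{H^\sigma}+\|X_\sigma\|_{L^{12}(I)}\lesssim\|z(t_0)\|_{H^\sigma}.\label{l3}
\end{gather}
\end{lem}
\begin{proof}
The bound on $F$ follows from \eqref{apriori}. By \eqref{duhamel} and Proposition \ref{strichartz},
\[
\|u_N\|_{L^p(I;L^q)}\lesssim N^{2/p-1}\big(\|P_Nz(t_0)\|_2+\|P_NF\|_{L^1(I;L^2)}\big).
\]
The pairs $(p,q)=(12,12/5)$ and $(24/11,24)$, with Minkowski's inequality, give \eqref{l1}. The pairs $(4,4)$ and $(3,6)$, with Bernstein's inequality, give \eqref{l2}.

Let $D$ denote the left side of \eqref{l3}. The same Strichartz bound, followed by \eqref{q2} with $K=1$, gives
\begin{align*}
D&\lesssim\|z(t_0)\|_{H^\sigma}+\|F\|_{L^1(I;H^\sigma)}\\
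&\lesssim\|z(t_0)\|_{H^\sigma}+\big(\|Y\|_{L^{24/11}(I)}^2+|I|\big)D.
\end{align*}
By \eqref{l1}, we can split $I$ into $O(1)$ intervals on each of which the last term can be absorbed. Iterating over them proves \eqref{l3}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{curved}}
\subsection{Increment of the higher norm}\label{incr}
Low frequencies are controlled by the conserved energy, so we only follow $P_{\geq K}z$.
\begin{prop}\label{increment}
If $K\geq T$, then
\[
\sup_{0\leq t\leq T}\|z(t)\|_{H^\sigma}\leq C\exp\big(C\|z\|_{S_{K,T}}^2\big)\big(\|z(0)\|_{H^\sigma}+K^\sigma\big).
\]
\end{prop}
\begin{proof}
Put
\[
W_j=\|P_{\geq K}z(j)\|_{H^\sigma}+K^\sigma,\qquad B_j=\sup_{j\leq t\leq j+1}\|z(t)\|_{Z_K}.
\]
By \eqref{apriori}, $\|z(j)\|_{H^\sigma}\lesssim W_j$. We combine \eqref{q2}, \eqref{l1} and \eqref{l3} with H\"older's inequality in time, noting that $\frac1{12}+2\cdot\frac{11}{24}=1$. This yields
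\[
\|P_{\geq K}(u^5)\|_{L^1([j,j+1];H^\sigma)}\lesssim B_j^2W_j.
\]
Also $\|P_{\geq K}u(t)\|_{H^\sigma}\lesssim K^{-1}W_j$ on $[j,j+1]$. Since $e^{-it\Lambda}$ is unitary on $H^\sigma$, formula \eqref{duhamel} gives
\[
W_{j+1}\leq\big(1+CB_j^2+CK^{-1}\big)W_j.
\]
Multiply these inequalities over $j$, use $T/K\leq1$, and apply \eqref{l3} between integer times.
\end{proof}

\subsection{Long time Strichartz bounds: the nonlinear flow}\label{long}
We now prove \eqref{goal}.
\begin{prop}\label{longnl}
If $(T,L)$ is dispersive and $K\geq LT^{5/4}$, then $\|z\|_{S_{K,T}}\lesssim1$.
\end{prop}

We first show that the nonlinearity at distant times contributes little to the amplitude.
\begin{lem}\label{far}
Let $(T,L)$ be dispersive and $N\geq L$. Suppose $|I|\leq1$ and $T^{-1/2}\leq t-t'\leq T$ for all $t'\in I$. Then
\[
N^{-3/2}\Big\|\int_IP_Ne^{-i(t-t')\Lambda}F(t')\dd t'\Big\|_\infty\lesssim T^{-3/2}.
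\]
\end{lem}
\begin{proof}
Let $\varepsilon=T^{-3/2}$. Expand $u^5$ into products with $N_1\geq\dots\geq N_5$. Write $u^5=G_1+G_2$, where $G_1$ collects the products with $N_2\leq\varepsilon N$. We will use that $\|u_{N_1}(t')\|_2\lesssim N_1^{-1}$ and
\[
\sum_{N_1}\min(1,N_1/N)^2N_1^{-1}\lesssim N^{-1}.
\]

For $G_1$, place the first factor in $L^\infty_tL^2_x$ and the other four in $L^4_tL^\infty_x$. By \eqref{product} and \eqref{l2},
\[
\|P_NG_1\|_{L^1(I;L^2)}\lesssim N^{-1}\Big(\sum_{R\leq\varepsilon N}R^{1/4}\Big)^4\lesssim\varepsilon.
\]
The linear part of $F$ satisfies $\|P_Nu\|_{L^1(I;L^2)}\lesssim N^{-1}\leq\varepsilon$, because $N\geq T^2$. By Bernstein's inequality, these two terms contribute $O(\varepsilon)$.

For $G_2$, place the first two factors in $L^\infty_tL^2_x$ and the other three in $L^3_tL^\infty_x$. This gives
\[
\|\widetilde P_NG_2\|_{L^1(I;L^1)}\lesssim N^{-1}\sum_{N_2>\varepsilon N}N_2^{-1}\Big(\sum_{R\leq N_2}R^{1/6}\Big)^3\lesssim N^{-3/2}\varepsilon^{-1/2}.
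\]
Since $(T,L)$ is dispersive, this term contributes at most a constant times
\[
N^{-3/2}\cdot N^3T^{-9/4}\cdot N^{-3/2}\varepsilon^{-1/2}=T^{-3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{longnl}]
Let $\tau=T^{-1/2}$ and $v(t)=e^{-it\Lambda}z(0)$. Let $\beta_j$ be the numbers of Proposition \ref{longlin} for $f=z(0)$. We will show that
\begin{equation}\label{pointwise}
\sup_{j\leq t\leq j+1}\|z(t)\|_{Z_K}\lesssim\beta_j+\tau,\qquad0\leq j<T.
\end{equation}
This suffices, because $\sum_j\beta_j^2\lesssim1$ and $T\tau^2=1$.

(1) \emph{Choice of a starting time.} For $j\geq1$, the interval $[j-1,j]$ contains at least $1/(2\tau)$ nonoverlapping intervals of length $\tau$. By \eqref{l1}, one of them, say $[t_j-\tau,t_j]$, satisfies
\begin{equation}\label{gap}
\|F\|_{L^1([t_j-\tau,t_j];L^2)}\lesssim\tau.
\end{equation}
Set $t_0=0$. For $0\leq j<T$, define
\[
I_j=[t_j,j+1]\subset J_j,\qquad v_j(t)=e^{-i(t-t_j)\Lambda}z(t_j).
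\]

(2) \emph{The distant past.} We have $v_0=v$. For $j\geq1$, formula \eqref{duhamel} gives
\[
v_j(t)-v(t)=-i\int_0^{t_j}e^{-i(t-t')\Lambda}F(t')\dd t'.
\]
Let $t\in I_j$ and $N\geq L$. Split $[0,t_j-\tau]$ into at most $T$ intervals of length at most one. On each of them $\tau\leq t-t'\leq T$, so Lemma \ref{far} applies. On $[t_j-\tau,t_j]$ we use \eqref{gap} and Bernstein's inequality. Thus
\[
N^{-3/2}\|P_N(v_j-v)(t)\|_\infty\lesssim T\cdot T^{-3/2}+\tau=2\tau.
\]
For $N<L$, we have $N^{-3/2}\|P_Nv_j(t)\|_\infty\lesssim1$, and the weight in the $Z_K$ norm is at most $(L/K)^{2/5}\leq\tau$. Altogether,
\begin{equation}\label{free}
\sup_{t\in I_j}\|v_j(t)\|_{Z_K}\lesssim\beta_j+\tau.
\end{equation}

(3) \emph{The recent past.} Write $w_N=\min(1,N/K)^{2/5}$ and $h=X_0Y^2$. By \eqref{l1}, $\|h\|_{L^1(I_j)}\lesssim1$. By \eqref{q1}, \eqref{Zprop} and \eqref{apriori}, at each time and for every $N$,
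\[
w_N\|P_N(u^5)\|_2\lesssim h\,\|z\|_{Z_N}\cdot w_N\|z\|_{Z_N}\lesssim h\,\|z\|_{Z_K}.
\]
For the linear part of $F$ we have $w_N\|P_Nu\|_2\lesssim w_NN^{-1}\leq K^{-2/5}\leq\tau$.

Apply \eqref{duhamel} from time $t_j$. Bernstein's inequality and \eqref{free} give, for $t\in I_j$,
\[
\|z(t)\|_{Z_K}\lesssim\beta_j+\tau+\int_{t_j}^th(t')\|z(t')\|_{Z_K}\dd t'.
\]
Gronwall's inequality now yields \eqref{pointwise}, since $[j,j+1]\subset I_j$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{curved}]
By time reversal we may assume $t\geq0$. Let $(T,L)$ be dispersive, and let $K$ be the smallest dyadic number with $K\geq LT^{5/4}$. Propositions \ref{increment} and \ref{longnl} give
\begin{equation}\label{step}
\sup_{0\leq t\leq T}\|z(t)\|_{H^\sigma}\leq C_0\big(\|z(0)\|_{H^\sigma}+(LT^{5/4})^\sigma\big),
\end{equation}
where $C_0\geq1$ does not depend on $T$ or $L$.

For Theorem \ref{main}, let $T$ be the smallest integer greater than $t$. A flat manifold is finitely covered by a flat torus, by Bieberbach's theorem, and we lift the solution to that torus. By Proposition \ref{kernel}(1) we can then take $LT^{5/4}=CT^4$. On the product of a surface with a circle, Proposition \ref{kernel}(2) gives $LT^{5/4}=CT^{27/4}\leq CT^7$. Since $\sigma=s-1$, both parts follow from \eqref{step}.

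For Theorem \ref{curved}, conservation of energy allows us to iterate \eqref{step} with the same constant. This gives
\[
\|z(t)\|_{H^\sigma}\leq(2C_0)^{1+t/T}\big(\|z(0)\|_{H^\sigma}+(LT^{5/4})^\sigma\big).
\]
In nonpositive curvature, let $T$ be the smallest integer greater than $\sqrt t$, and take $L=e^{CT}$ as in Proposition \ref{kernel}(3). This proves part (1). If $M$ is non-refocusing, fix $T$ with $\log(2C_0)\leq\varepsilon T$, and take $L$ from Proposition \ref{kernel}(4). This proves part (2).
\end{proof}

\end{document}
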